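\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Resonances and observability for the Schr\"odinger equation in an ellipse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine where the Schr\"odinger equation in a non-circular ellipse, with Dirichlet conditions and a continuous potential, can be observed. A continuous weight observes all solutions, in any positive time, if and only if it vanishes identically on none of three curves: the boundary and the two axes. A weight on the boundary observes the normal derivative if and only if it is positive at one end of each axis. Both statements follow from a description of the high-frequency limits of position densities, whose singular part is a combination of the arc-length measures of the three curves. The proof decomposes the joint spectrum of the ellipse into resonant lines. Each line carries a Schr\"odinger equation on a circle, as in Maci\`a's analysis of the flat torus.
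\end{abstract}

\section{Introduction}

This article concerns the Schr\"odinger equation in the ellipse
\[
\Omega:=\Big\{z=(x,y)\in\R^2:\ \frac{x^2}{1+B^2}+\frac{y^2}{B^2}<1\Big\},\qquad B>0,
\]
whose foci are $(\pm1,0)$. Every non-circular ellipse is similar to one of these. Let $H$ be the operator $-\Delta$ with Dirichlet conditions, let $V\in C(\Ob)$ be real, and put $H_V:=H+V$. The equation is
\begin{equation}\label{Schrod}
i\partial_tu=H_Vu,\qquad u|_{t=0}=u_0 .
\end{equation}
Given $T>0$ and continuous non-negative weights $a$ on $\Ob$ and $b$ on $\partial\Omega$, we ask whether there is a constant $C$ such that
\begin{align}
\|u_0\|^2&\le C\int_0^T\!\!\int_\Omega a\,|u|^2\,dz\,dt&&\text{for all }u_0\in L^2(\Omega),\label{ObsInt}\\
\|\nabla u_0\|^2&\le C\int_0^T\!\!\int_{\partial\Omega} b\,|\partial_nu|^2\,dl\,dt&&\text{for all }u_0\in H^1_0(\Omega).\label{ObsBd}
\end{align}
Here $\|\cdot\|$ is the norm of $L^2(\Omega)$ and $dl$ is arc length. These \emph{observability inequalities} are the dual form of exact controllability.

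Lebeau \cite{Leb} proved that observability holds under the geometric control condition, which asks that every billiard trajectory meet the observed region. The condition is not necessary. On rectangles and flat tori any open set suffices \cite{Jaf,AM,BZ,BBZ}. Anantharaman, L\'eautaud and Maci\`a \cite{ALM} showed that in the disc it is enough to observe near one point of the boundary. For integrable Hamiltonians given in action-angle variables, and without boundary, see Anantharaman, Fermanian-Kammerer and Maci\`a \cite{AFM} and Wunsch \cite{Wun}.

The ellipse is the other classical integrable convex billiard. Its separated eigenfunctions have been studied since Keller and Rubinow \cite{KR}; see \cite{HZ} and, for concentration on a hyperbolic orbit, \cite{CP}. Such results give obstructions to observability. They do not control superpositions of eigenfunctions with close eigenvalues, which may concentrate near periodic trajectories. The proof in \cite{ALM} uses the rotational symmetry of the disc. To our knowledge, no general criterion beyond that of \cite{Leb} was available for a non-circular ellipse. We prove the following.

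\begin{theorem}\label{ThmObs}
Let $V\in C(\Ob)$ be real and let $T>0$.
\begin{enumerate}
\item[(i)] Inequality (\ref{ObsInt}) holds if and only if $a$ is positive at some point of $\partial\Omega$, at some point of the major axis, and at some point of the minor axis.
\item[(ii)] Inequality (\ref{ObsBd}) holds if and only if $b$ is positive at an end of the major axis and at an end of the minor axis.
\end{enumerate}
\end{theorem}

The axes are understood as closed segments. Thus two arbitrarily small neighbourhoods of consecutive vertices suffice, although they do not satisfy the geometric control condition. One small neighbourhood never suffices, however close the ellipse is to a disc.\smallskip

\noindent\emph{Caustics.} The operator
\[
K:=-(x\partial_y-y\partial_x)^2+\partial_y^2
\]
commutes with $H$. There is an orthonormal basis $(\varphi_j)$ of $L^2(\Omega)$ with
\[
H\varphi_j=\lambda_j^2\varphi_j,\qquad K\varphi_j=\sigma_j\lambda_j^2\varphi_j,\qquad \lambda_j>0,\quad -1\le\sigma_j\le B^2 .
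\]
The parameter $\sigma$ labels the confocal conic $x^2/(1+\sigma)+y^2/\sigma=1$ to which a billiard trajectory is tangent. We call $\sigma$ \emph{regular} if it lies in $(-1,0)\cup(0,B^2)$. The corresponding trajectories sweep out an open set $\Omega_\sigma\subset\Omega$. It is the exterior of an ellipse if $\sigma>0$, and the region between the branches of a hyperbola if $\sigma<0$. To the three \emph{singular} values $\sigma=-1,0,B^2$ we attach the minor axis, the major axis and $\partial\Omega$, in this order. We write $\rho_\sigma$ for the normalized arc-length measure of that curve.

Let $u_n\rightharpoonup0$ in $L^2(\Omega)$. After extraction of a subsequence,
\begin{equation}\label{defm}
\sum_j|\langle u_n,\varphi_j\rangle|^2\delta_{\sigma_j}\rightharpoonup m,
\end{equation}
where $m$ is a positive measure on $[-1,B^2]$. Theorem \ref{ThmObs} rests on the next result, whose precise form is Theorem \ref{ThmComplete} below.

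\begin{theorem}\label{ThmLim}
Let $u_n\rightharpoonup0$ satisfy (\ref{defm}), and let $\chi\in C_c^\infty(\R)$ be non-negative with integral one. Every weak limit, as a measure on $\Ob$, of the densities $\int\chi(t)|e^{-itH_V}u_n|^2dt$ has the form
\[
m(\{-1\})\,\rho_{-1}+m(\{0\})\,\rho_0+m(\{B^2\})\,\rho_{B^2}+\varrho(z)\,dz,\qquad 0\le\varrho\in L^1(\Omega).
\]
The support of $\varrho$ contains $\Omega_\sigma$ for every regular $\sigma\in\operatorname{supp}m$.
\end{theorem}

\noindent\emph{Resonant caustics.} The difficulty lies in the dense set of caustics whose trajectories are periodic. On the torus, Maci\`a \cite{Mac} resolved the same difficulty by keeping the Fourier coefficients along each resonant line as a vector in $L^2$ of a circle. In the high-frequency limit this vector follows a one-dimensional Schr\"odinger equation; potentials were included in \cite{AM,BZ}. We transfer that idea to the ellipse. The joint spectrum of $H$ and $K$ is locally a lattice, and multiplication operators are asymptotically Toeplitz matrices on it. The equations on resonant lines are dispersive because of a twist condition, whose role was identified in \cite{Wun,AFM}. No Fourier integral operator is needed. For part (ii) of Theorem \ref{ThmObs}, we show that the boundary observation is asymptotically an interior observation by a weight depending on $z$ and $\sigma$.

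\section{The joint spectrum}

\subsection{Separation of variables}

We use the coordinates $x=\cosh r\cos\theta$, $y=\sinh r\sin\theta$, with $0\le r\le r_0$ and $\sinh r_0=B$. Put
\[
q_1:=\sinh^2r-\sigma,\qquad q_2:=\sin^2\theta+\sigma,\qquad q:=q_1+q_2 .
\]
The Euclidean metric is $q\,(dr^2+d\theta^2)$. We have $K=-\operatorname{div}(\kappa\nabla)$, where the symmetric matrix $\kappa(z)$ is given by
\[
\kappa(z)\zeta\cdot\zeta=(x\eta-y\xi)^2-\eta^2,\qquad\zeta=(\xi,\eta).
\]
This is the product of the angular momenta about the two foci. The vectors $\partial_r$ and $\partial_\theta$ are eigenvectors of $\kappa$, with eigenvalues $-\sin^2\theta$ and $\sinh^2r$. Hence
\[
\Delta=q^{-1}(\partial_r^2+\partial_\theta^2),\qquad K=q^{-1}(\sin^2\theta\,\partial_r^2-\sinh^2r\,\partial_\theta^2).
\]

If $\varphi$ is an eigenfunction of $H$, then $\partial_\theta^2\varphi$ and $\partial_r^2\varphi$ vanish on $\partial\Omega$, and so does $K\varphi$. The operator $K$ is symmetric on the domain $D(H)$, and it commutes with $\Delta$ and with the reflections in the axes. This gives the basis $(\varphi_j)$, which we take real and of definite parity in $x$ and in $y$. The bounds on $\sigma_j$ follow from $-1\le\kappa\le B^2$.

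A joint eigenfunction with parameters $(\lambda,\sigma)$ satisfies $\partial_r^2\varphi=-\lambda^2q_1\varphi$ and $\partial_\theta^2\varphi=-\lambda^2q_2\varphi$. So $\varphi_j=Z_1(r)Z_2(\theta)$, with
\begin{equation}\label{ODE}
Z_1''+\lambda^2q_1Z_1=0\ \text{ on }(0,r_0),\qquad Z_2''+\lambda^2q_2Z_2=0\ \text{ on }(0,\pi/2),
\end{equation}
and $Z_1(r_0)=0$. At $0$, both factors satisfy the Dirichlet condition if $\varphi_j$ is odd in $y$, and the Neumann condition if it is even. At $\pi/2$, the factor $Z_2$ satisfies the Dirichlet or the Neumann condition according as $\varphi_j$ is odd or even in $x$. Conversely, every non-zero product of this kind, extended by reflection, is a multiple of some $\varphi_j$.

For regular $\sigma$ we have $\Omega_\sigma=\{q_1>0,\ q_2>0\}$. Let $\rho_\sigma$ be the probability measure on $\Omega_\sigma$ proportional to $(q_1q_2)^{-1/2}dz$. Its density depends continuously on $\sigma$ in $L^1(\Omega)$. For every $\sigma\in[-1,B^2]$ we write $\rho_\sigma(g):=\int g\,d\rho_\sigma$.

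The \emph{actions} are
\[
I(\sigma)=(I_1,I_2):=\Big(\int_0^{r_0}(q_1)_+^{1/2}dr,\ \int_0^{\pi/2}(q_2)_+^{1/2}d\theta\Big).
\]
Both are positive for regular $\sigma$, and $I_1'<0<I_2'$. So the map $J:\lambda(1,\sigma)\mapsto\lambda I(\sigma)$ is a diffeomorphism from each of the two open cones of regular slopes onto its image. On that image define $\E(\lambda I(\sigma)):=\lambda^2$. This function is smooth and homogeneous of degree two. The next lemma is the classical monotonicity of the rotation number (compare \cite{CR}); we include a proof.

\begin{lemma}\label{LemTwist}
Let $\Sigma$ be a compact interval of regular values. There is $c_\Sigma>0$ such that $|\E''(I(\sigma))p\cdot p|\ge c_\Sigma|p|^2$ whenever $\sigma\in\Sigma$ and $p\cdot\nabla\E(I(\sigma))=0$.
\end{lemma}

\begin{proof}
Differentiating $\E(I(\sigma))=1$ gives $\nabla\E\cdot I'=0$ and $\E''I'\cdot I'=-\nabla\E\cdot I''$. It therefore suffices to show that $(I_1'/I_2')'\ne0$.

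Let $F(v):=|v(v+1)(v-\sigma)|^{-1/2}$. The substitutions $v=\sinh^2r$ and $v=-\sin^2\theta$ give
\[
-4I_1'=\int_{\max(\sigma,0)}^{B^2}F\,dv,\qquad 4I_2'=\int_{-1}^{\min(\sigma,0)}F\,dv=\int_{\max(\sigma,0)}^\infty F\,dv=:\mathcal D .
\]
The equality of the last two integrals is the standard identity between real half-periods of an elliptic integral. Thus $I_1'/I_2'=\mathcal N/\mathcal D-1$, where $\mathcal N:=\int_{B^2}^\infty F\,dv$.

If $\sigma>0$, then $\mathcal N'>0$, while $\mathcal D=\int_{-1}^0F\,dv$ has negative derivative. If $\sigma<0$, then $\mathcal N'/\mathcal N$ and $\mathcal D'/\mathcal D$ are the averages of $\frac12(v-\sigma)^{-1}$, with weight $F$, over $(B^2,\infty)$ and $(0,\infty)$. That function is strictly decreasing, so $\mathcal N'/\mathcal N<\mathcal D'/\mathcal D$. In both cases $(\mathcal N/\mathcal D)'\neq0$.
\end{proof}

\subsection{Commutators and localization}

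Define the bounded operator $\K$ by $\K\varphi_j=\sigma_j\varphi_j$, so that $K=\K H$ on $D(H)$. Set
\[
P=(P_1,P_2):=(H^{1/2},\K H^{1/2}),\qquad U_s:=e^{is\cdot P},\quad s\in\R^2 .
\]
The joint eigenvalues of $P$ are the points $w_j:=\lambda_j(1,\sigma_j)$. Let $\mathcal H(\alpha,R)$ be the span of the $\varphi_j$ with $|w_j-\alpha|\le R$. Functions on $\Ob$ are identified with multiplication operators.

\begin{lemma}\label{LemComm}
If $g\in C^\infty(\Ob)$, then $[P_1,g]$ and $[P_2,g]$ are bounded. If $g\in C(\Ob)$, then $[\K,g]$ is compact and $\|U_sgU_s^*-g\|\to0$ as $s\to0$. Moreover, $[\K,e^{-itH_V}]$ is compact and
\begin{equation}\label{Duh}
\|U_se^{-itH_V}U_s^*-e^{-itH_V}\|\le|t|\,\|U_sVU_s^*-V\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be smooth, and let $g_{ij}:=\langle g\varphi_j,\varphi_i\rangle$. Since $\varphi_i$ and $g\varphi_j$ vanish on $\partial\Omega$, the matrices
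\[
M_{ij}:=(\lambda_i^2-\lambda_j^2)g_{ij},\qquad N_{ij}:=(\sigma_i\lambda_i^2-\sigma_j\lambda_j^2)g_{ij}
\]
are those of the first-order differential operators $[-\Delta,g]$ and $[K,g]$. So $MH^{-1/2}$ is bounded, and by duality so is $H^{-1/2}M$. By interpolation, $H^{-1/4}MH^{-1/4}$ is bounded. The same holds for $N$. Now
\[
(\lambda_i-\lambda_j)g_{ij}=\frac{M_{ij}}{\lambda_i+\lambda_j},\qquad
(\sigma_i\lambda_i-\sigma_j\lambda_j)g_{ij}=\frac{2N_{ij}}{\lambda_i+\lambda_j}-\frac{(\sigma_i\lambda_i+\sigma_j\lambda_j)M_{ij}}{(\lambda_i+\lambda_j)^2}.
\]
The factors $(\lambda_i\lambda_j)^{1/2}/(\lambda_i+\lambda_j)$ and $\lambda_i^{3/2}\lambda_j^{1/2}/(\lambda_i+\lambda_j)^2$ are Schwartz functions of $\log\lambda_i-\log\lambda_j$. By Fourier inversion, multiplying the entries of a matrix by such a factor is an average of conjugations by imaginary powers of $H$, with an integrable weight. It therefore preserves boundedness. Since $\K$ is bounded, both commutators $[P_1,g]$ and $[P_2,g]$ are bounded.

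It follows that $\|U_sgU_s^*-g\|\le C|s|$, and that $[\K,g]=([P_2,g]-\K[P_1,g])H^{-1/2}$ is compact. The statements for continuous $g$ follow by uniform approximation. The last two assertions follow from Duhamel's formula, because $\K$ and $U_s$ commute with $H$.
\end{proof}

We shall also use the following continuous version of the IMS localization formula.

\begin{lemma}\label{LemLoc}
Let $\mathsf P$ be a $d$-tuple of self-adjoint operators with a joint orthonormal eigenbasis, and let $\mathsf U_s:=e^{is\cdot\mathsf P}$. Fix a real $\psi\in C_c^\infty(\R^d)$, supported in the unit ball, with $\int\psi^2=1$. Put $v_\alpha:=R^{-d/2}\psi((\mathsf P-\alpha)/R)v$. For every bounded operator $G$,
\begin{equation}\label{IMS}
\int_{\R^d}\langle Gv_\alpha,v_\alpha\rangle\,d\alpha=\frac1{(2\pi)^d}\int_{\R^d}|\widehat\psi(s)|^2\langle G\mathsf U_{s/R}v,\mathsf U_{s/R}v\rangle\,ds .
\end{equation}
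In particular $\int\|v_\alpha\|^2d\alpha=\|v\|^2$. If $\|\mathsf U_s^*G\mathsf U_s-G\|\to0$ as $s\to0$, then (\ref{IMS}) differs from $\langle Gv,v\rangle$ by $o(1)\|v\|^2$ as $R\to\infty$. The error depends only on $\|G\|$ and on this modulus of continuity.
\end{lemma}

\begin{proof}
For finite combinations of eigenvectors, (\ref{IMS}) is Plancherel's theorem in $\alpha$. It extends by density. The last assertion follows by dominated convergence.
\end{proof}

Finally we recall Rellich's identity. Let $X$ be a smooth real vector field on $\Ob$, with symmetrized gradient $\mathsf D$. The operator $\mathsf X:=X\cdot\nabla+\frac12\operatorname{div}X$ is skew-symmetric on $H_0^1(\Omega)$. For $u\in D(H)$ and $E\in\R$, integration by parts gives
\begin{equation}\label{Rellich}
\int_{\partial\Omega}X\cdot n\,|\partial_nu|^2dl=2\int_\Omega\mathsf D\nabla u\cdot\nabla\overline u\,dz-2\re\langle(H-E)u,\mathsf Xu\rangle+O(\|u\|\,\|\nabla u\|).
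\end{equation}

\subsection{Local structure near a regular caustic}

Let $\sigma$ be regular. If $\sigma<0$, put $L:=\frac\pi2\Z\times\frac\pi2\Z$ and $\mathcal J:=L$. If $\sigma>0$, put $L:=\pi\Z\times\frac\pi2\Z$ and let $\mathcal J$ be the disjoint union of two copies of $L$, one for each sense of rotation.

\begin{proposition}\label{PropLattice}
Let $\alpha_n\in\R^2$ satisfy $\alpha_{n,1}\to+\infty$ and $\alpha_{n,2}/\alpha_{n,1}\to\sigma$, with $\sigma$ regular. There are orthonormal vectors $e_k^n$, $k\in\mathcal J$, each defined for large $n$, with the following properties.
\begin{enumerate}
\item[(a)] For every $R$ there is a finite set $F\subset\mathcal J$ such that $\mathcal H(\alpha_n,R)\subset\operatorname{span}\{e_k^n:k\in F\}$ for large $n$.
\item[(b)] There are $E_n\to\infty$ and $\omega_n\in\R^2$, with $\omega_n/\alpha_{n,1}\to\nabla\E(I(\sigma))$, such that for each $k$
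\[
\|(H-\varepsilon_n(k))e_k^n\|+\|(\K-\sigma)e_k^n\|\to0,\qquad\varepsilon_n(k):=E_n+\omega_n\cdot k+\tfrac12\E''(I(\sigma))k\cdot k .
\]
\item[(c)] Let $g\in C(\Ob)$. If $k$ and $l$ lie in different copies of $L$, then $\langle ge_l^n,e_k^n\rangle\to0$. If they lie in the same copy, then $\langle ge_l^n,e_k^n\rangle$ tends to a number $\widehat g(k-l)$ that depends only on $g$, the copy and $k-l$. Moreover $\widehat g(0)=\rho_\sigma(g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the Liouville--Green and Airy approximations \cite[Ch.~10, Thm.~3.1 and Ch.~11, Thm.~7.1]{Olv}, in the following form. Let $\sigma'$ vary in a compact regular neighbourhood of $\sigma$, and take $q_1,q_2$ with parameter $\sigma'$. Each $q_i$ is increasing on its interval in (\ref{ODE}) and positive at the right end. It has at most one zero there, which is simple and interior. Also $q_i'(0)=0$.

Let $Z_i$ solve (\ref{ODE}) with the Dirichlet or the Neumann condition at $0$, and let $S_i$ be the primitive of $(q_i)_+^{1/2}$ vanishing at $0$. Put $\vartheta_i:=\pi/4$ if $q_i(0)<0$. If $q_i(0)>0$, put $\vartheta_i:=0$ in the Dirichlet case and $\vartheta_i:=\pi/2$ in the Neumann case. Then $Z_i$ can be normalized so that, uniformly in $\sigma'$ as $\lambda\to\infty$,
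\begin{equation}\label{WKB1}
\big\|Z_i-\mathbf 1_{q_i>0}\,q_i^{-1/4}\sin(\lambda S_i+\vartheta_i)\big\|_{L^2}\to0 .
\end{equation}
At the right end of the interval, the vector $\big(\lambda^{-1}q_i^{-1/2}(q_i^{1/4}Z_i)',\,q_i^{1/4}Z_i\big)$ has polar angle
\begin{equation}\label{WKB2}
\Theta_i(\lambda,\sigma')=\lambda I_i(\sigma')+\vartheta_i+\lambda^{-1}c_i(\sigma')+O(\lambda^{-2}).
\end{equation}
Here $\Theta_i$ and $c_i$ are continuous, and $c_i$ does not depend on the condition at $0$.\footnote{When $q_i(0)<0$, either condition selects the Airy solution $\mathrm{Ai}$ up to an exponentially small error.}\smallskip

\emph{Labels.} Since $q_2'(\pi/2)=0$, the conditions at the right ends read $\Theta_1\in\pi\Z$, together with $\Theta_2\in\pi\Z$ for functions odd in $x$ and $\Theta_2\in\frac\pi2+\pi\Z$ for functions even in $x$. We call $(\Theta_1-\vartheta_1,\Theta_2-\vartheta_2)$ the label of the eigenfunction. If $\sigma<0$, the labels lie in $(0,-\pi/4)+L$, and each point of this set is allowed by exactly one of the four parity classes. If $\sigma>0$, they lie in $(-\pi/4,0)+L$, and each point is allowed by exactly two classes, one even and one odd in $y$.

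As a function of $w=\lambda(1,\sigma')$, the vector $\Theta-\vartheta$ is continuous and differs from $J(w)$ by $O(\lambda^{-1})$. By Brouwer's theorem, every allowed point that is large and has direction close to $I(\sigma)$ is the label of an eigenfunction in the given class. This eigenfunction is unique. Indeed, two of them would have parameters $w$ within $O(\lambda^{-1})$ of each other, and by (\ref{WKB1}) they could not be orthogonal.

Let $j_n$ be a label nearest to $J(\alpha_n)$. If $\sigma<0$, let $e_k^n$ be the eigenfunction with label $j_n+k$. If $\sigma>0$, let the two vectors attached to $k\in L$ be $(\varphi^{\rm even}\pm i\varphi^{\rm odd})/\sqrt2$, formed from the two eigenfunctions with that label. The signs of the eigenfunctions are fixed below. Property (a) is now clear.\smallskip

\emph{Eigenvalues.} An eigenfunction with label $j_n+k$ and joint eigenvalue $w=\lambda(1,\sigma')$ satisfies
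\[
J(w)=j_n+k-\lambda^{-1}c(\sigma')+O(\lambda^{-2}),\qquad c=(c_1,c_2).
\]
Thus $\sigma'\to\sigma$. By homogeneity and Taylor's formula,
\[
\lambda^2=\E(j_n)+\nabla\E(j_n)\cdot k+\tfrac12\E''(I(\sigma))k\cdot k-\nabla\E(I(\sigma))\cdot c(\sigma)+o(1).
\]
This proves (b), with $\omega_n=\nabla\E(j_n)$.\smallskip

\emph{Matrix elements.} If $\sigma<0$, we parametrize $\Omega$, up to a null set, by $|r|<r_0$ and $0<\theta<\pi$. If $\sigma>0$, we use $0<r<r_0$ and $0<\theta<2\pi$. Put $\widetilde S_1(r):=\int_r^{r_0}(q_1)_+^{1/2}$. Extend (\ref{WKB1}) by reflection, using the conditions on $\Theta_1$ and $\Theta_2$. With a suitable choice of signs, $e_k^n$ equals, up to $o(1)$ in $L^2(\Omega)$,
\[
C_\sigma\mathbf 1_{\Omega_\sigma}(q_1q_2)^{-1/4}\sin(\lambda\widetilde S_1)\sin(\lambda S_2+\pi/4)\qquad\text{or}\qquad
C_\sigma\mathbf 1_{\Omega_\sigma}(q_1q_2)^{-1/4}\sin(\lambda\widetilde S_1)\,e^{\pm i\lambda S_2},
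\]
for $\sigma<0$ and $\sigma>0$ respectively. Here $C_\sigma>0$ is independent of $k$, the amplitude is taken at $\sigma$, and the phases are taken at $w=J^{-1}(j_n+k)$.

Inside $\Omega_\sigma$, the phases $\lambda\widetilde S_1$ and $\lambda S_2$ are smooth and homogeneous of degree one in $j_n+k$. So the differences of their values at $l$ and at $k$ converge locally uniformly to functions $\Phi_1$ and $\Phi_2$ that depend linearly on $l-k$. In the product $e_l^n\overline{e_k^n}$, every term containing a sum of phases tends weakly to zero, by the Riemann--Lebesgue lemma. The limit of $\langle ge_l^n,e_k^n\rangle$ is therefore
\[
\int g\cos\Phi_1\cos\Phi_2\,d\rho_\sigma\quad(\sigma<0),\qquad\int g\cos\Phi_1\,e^{\pm i\Phi_2}\,d\rho_\sigma\quad(\sigma>0,\text{ equal signs}),
\]
and it is zero for opposite signs. This proves (c).
\end{proof}

\section{Resonant lines and the Schr\"odinger flow}

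Fix $\chi$ as in Theorem \ref{ThmLim}. For a bounded operator $\A$ put
\[
G[\A]:=\int\chi(t)\,e^{itH_V}\A\,e^{-itH_V}dt .
\]
Let $u_n\rightharpoonup0$ satisfy (\ref{defm}). By Lemma \ref{LemComm}, continuous functions of $z$ and of $\K$ commute modulo compact operators. So $g\otimes f\mapsto gf(\K)$ extends to a $*$-homomorphism from $C(\Ob\times[-1,B^2])$ to the Calkin algebra. Compact operators $\A$ satisfy $\langle G[\A]u_n,u_n\rangle\to0$. After a diagonal extraction we obtain a positive measure $\Pi$ on $\Ob\times[-1,B^2]$ such that
\[
\langle G[gf(\K)]u_n,u_n\rangle\to\int g(z)f(\sigma)\,d\Pi .
\]
The $z$-marginal of $\Pi$ is the limit considered in Theorem \ref{ThmLim}. Its $\sigma$-marginal is $m$, because $[f(\K),e^{-itH_V}]$ is compact.

An \emph{observable} is an operator
\[
\A=g^0+\tfrac12(g^1\K+\K g^1),\qquad g^0,g^1\in C(\Ob)\text{ real},
\]
and its symbol is $g_\sigma:=g^0+\sigma g^1$. Lemma \ref{LemComm} gives, for real continuous $f$,
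\begin{equation}\label{PiA}
\langle G[\A]f(\K)u_n,f(\K)u_n\rangle\to\int g_\sigma(z)f(\sigma)^2d\Pi .
\end{equation}
A \emph{quasimode} is a bounded sequence $(v_n)$ such that $\|(H-E_n)v_n\|$ is bounded for some $E_n\to\infty$. We call $\A$ \emph{non-negative} if $\liminf\langle\A v_n,v_n\rangle\ge0$ for every quasimode. Multiplication by a function $g\ge0$ is an example. In general the symbol of a non-negative observable may change sign.

\begin{theorem}\label{ThmComplete}
The measure $\Pi$ has the following properties.
\begin{enumerate}
\item[(i)] If $\sigma$ is singular, the restriction of $\Pi$ to $\Ob\times\{\sigma\}$ is $m(\{\sigma\})\rho_\sigma$.
\item[(ii)] Let $\Sigma$ be a compact interval of regular values and let $\A$ be a non-negative observable. For every real continuous $f$ supported in $\Sigma$,
\[
c\int f^2dm\le\int g_\sigma f^2d\Pi\le C\max_{\sigma\in\Sigma}\rho_\sigma(g_\sigma)\int f^2dm .
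\]
Here $C$ depends only on $\Sigma$, $\chi$ and $\|V\|_\infty$. The constant $c\ge0$ is independent of $f$, and it is positive if $\rho_\sigma(g_\sigma)>0$ on $\Sigma$.
\end{enumerate}
\end{theorem}

We prepare the proof with two lemmas. The first contains the resonant analysis.

\begin{lemma}\label{LemRes}
Let $\Sigma$ and $\A$ be as in Theorem \ref{ThmComplete}(ii). There are constants $c$ and $C$, as described there, with the following property. Let $R>0$, let $\alpha_n$ be as in Proposition \ref{PropLattice} with $\sigma\in\Sigma$, and let $v_n\in\mathcal H(\alpha_n,R)$ be unit vectors. Then every accumulation point of $\langle G[\A]v_n,v_n\rangle$ lies in $[c,\,C\rho_\sigma(g_\sigma)]$. The constants do not depend on $R$.
\end{lemma}

\begin{proof}
We pass freely to subsequences. Write $v_n(t):=e^{-itH_V}v_n$, and let $t$ range over a fixed interval $[-T,T]$ containing $\operatorname{supp}\chi$.\smallskip

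\emph{Tightness.} By (\ref{Duh}),
\[
\|e^{-is\cdot\alpha_n}U_sv_n(t)-v_n(t)\|\le R|s|+T\|U_sVU_s^*-V\| .
\]
Average this in $s$ against a smooth probability density supported near $0$. The Fourier transform of that density has modulus at most $1/2$ outside some ball. Hence, for every $\eta>0$, there is $R'$ such that $v_n(t)$ is within $\eta$ of $\mathcal H(\alpha_n,R')$ for all $n$ and $t$. By Proposition \ref{PropLattice}(a), it is within $\eta$ of the span of $\{e_k^n:k\in F\}$ for large $n$, where $F$ is finite and independent of $n$.\smallskip

\emph{The resonant lines.} We may assume that $\omega_n\cdot k$ converges in $[-\infty,\infty]$ for every $k\in L$. The $k$ with finite limit form a subgroup $L_0$ orthogonal to $\nabla\E(I(\sigma))$. So either $L_0=\{0\}$, or $L_0=\Z p$ with $p\neq0$. Partition each copy of $L$ into cosets of $L_0$. If $k$ and $l$ are in the same copy but in different cosets, then $|\varepsilon_n(k)-\varepsilon_n(l)|\to\infty$. If $L_0=\Z p$, then on the coset $\Gamma=k_0+\Z p$ we have
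\[
\varepsilon_n(k_0+\ell p)-\varepsilon_n(k_0)\to\mu\ell^2+\tau_\Gamma\ell,\qquad\mu:=\tfrac12\E''(I(\sigma))p\cdot p,
\]
for some real $\tau_\Gamma$. Since $|p|\ge\pi/2$, Lemma \ref{LemTwist} bounds $|\mu|$ from below by a constant $\mu_0>0$ that depends only on $\Sigma$.\smallskip

\emph{Passage to the limit.} Put $d_k^n(t):=e^{it\varepsilon_n(k)}\langle v_n(t),e_k^n\rangle$. By Proposition \ref{PropLattice}(b) and tightness,
\[
i\partial_td_k^n=\sum_{l\in F}e^{it(\varepsilon_n(k)-\varepsilon_n(l))}\langle Ve_l^n,e_k^n\rangle\,d_l^n+O(\eta)+o(1).
\]
Each sequence $(d_k^n)_n$ is equi-Lipschitz, so we may assume that it converges uniformly to some $d_k$. Tightness gives $\sum_k|d_k(t)|^2=1$. Integrate the equation in $t$, let $n\to\infty$, and then let $F$ increase to $\mathcal J$. The terms coupling different copies disappear by Proposition \ref{PropLattice}(c). Those coupling different cosets disappear by the Riemann--Lebesgue lemma. The same argument applies to the finite sum that approximates $\langle G[\A]v_n,v_n\rangle$. In that sum, $\langle\A e_l^n,e_k^n\rangle\to\widehat{g_\sigma}(k-l)$ for $k$ and $l$ in the same copy.

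If $L_0=\{0\}$, only diagonal terms remain, and $\langle G[\A]v_n,v_n\rangle\to\rho_\sigma(g_\sigma)$. This limit is non-negative, since $(e_0^n)$ is a quasimode, and the lemma holds in this case.

Suppose now that $L_0=\Z p$. For real $g\in C(\Ob)$, every finite section of the Hermitian matrix $(\widehat g((\ell-\ell')p))_{\ell,\ell'\in\Z}$ has norm at most $\|g\|_\infty$. So this matrix represents multiplication by a real function $g^\flat$ on the circle $\T$, with $\|g^\flat\|_\infty\le\|g\|_\infty$ and with mean $\rho_\sigma(g)$. The function $g^\flat$ may depend on the copy of $L$. The limit equations say that
\[
v_\Gamma(t,x):=\sum_{\ell\in\Z}e^{-it(\mu\ell^2+\tau_\Gamma\ell)}d_{k_0+\ell p}(t)\,e^{i\ell x}
\]
solves
\begin{equation}\label{Eff}
i\partial_tv_\Gamma=(\mu D^2+\tau_\Gamma D+V^\flat)v_\Gamma\quad\text{on }\T,\qquad D:=-i\partial_x .
\end{equation}
With normalized measure on $\T$, we also obtain
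\begin{equation}\label{EffObs}
\sum_\Gamma\|v_\Gamma(0)\|_{L^2(\T)}^2=1,\qquad
\langle G[\A]v_n,v_n\rangle\to\sum_\Gamma\int\chi(t)\int_\T g_\sigma^\flat\,|v_\Gamma|^2dx\,dt .
\end{equation}

Any fixed finite combination of the vectors $e^n_{k_0+\ell p}$ is a quasimode. Since $\A$ is non-negative, it follows that $g_\sigma^\flat\ge0$. We may thus apply Proposition \ref{PropCircle} of the Appendix to each term of (\ref{EffObs}). Its upper constant depends only on $\mu_0$, $\|V\|_\infty$ and $\chi$. Its lower constant depends in addition on $\max_\Sigma\|g_\sigma\|_\infty$ and $\min_\Sigma\rho_\sigma(g_\sigma)$. Summation over $\Gamma$ concludes the proof.
\end{proof}

For the singular values we use the propagation theorem for semiclassical measures (G\'erard and Leichtnam \cite{GL}; see \cite{Bur} for approximate solutions and gliding rays). Let $h_n\to0$, and let $v_n\in D(H)$ be unit vectors with $\|(h_n^2H-1)v_n\|=o(h_n)$, extended by zero to $\R^2$. Then every semiclassical measure $\nu$ of $(v_n)$ is a probability measure on $\Ob\times\mathbb S^1$, and it projects onto the corresponding limit of $|v_n|^2dz$. It is invariant under the billiard flow, in which vectors tangent to $\partial\Omega$ glide along $\partial\Omega$ with unit speed.

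\begin{lemma}\label{LemSing}
Let $\sigma$ be singular, and let $(v_n)$ be a quasimode of unit vectors with $\|(\K-\sigma)v_n\|\to0$. Then $|v_n|^2dz\rightharpoonup\rho_\sigma$.
\end{lemma}

\begin{proof}
Put $h:=E_n^{-1/2}$, and let $\nu$ be a semiclassical measure of $(v_n)$. In $L^2(\Omega)$ we have
\[
(h^2K-\sigma)v_n=\K(h^2H-1)v_n+(\K-\sigma)v_n\to0 .
\]
By (\ref{Rellich}) with $X=z$, the sequence $h\partial_nv_n$ is bounded in $L^2(\partial\Omega)$. So the boundary term created by the extension by zero is $O(h^{1/2})$ in the semiclassical space $H_h^{-1}(\R^2)$. Consequently $\nu$ is carried by the set $\{\kappa(z)\zeta\cdot\zeta=\sigma\}$.

For $\sigma=-1$, this set is the periodic orbit along the minor axis. For $\sigma=B^2$, it consists of the two gliding orbits. For $\sigma=0$, it consists of the chords through a focus. An orbit of the last kind passes alternately through the two foci. Consider the angle, at the current focus, between the orbit and the direction of the other focus. At each reflection, the tangent of half this angle is multiplied by a fixed factor larger than one. Hence the orbit converges to the major axis, and by Poincar\'e recurrence $\nu$ is carried by the orbit along that axis. In all three cases, invariance implies that $\nu$ projects onto $\rho_\sigma$.
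\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmComplete}]
(i) Let $\sigma$ be singular, $g\in C(\Ob)$ real, and $R,\eta>0$. By Lemma \ref{LemSing} and an argument by contradiction, there are $E_0$ and $C_0$ such that
\begin{equation}\label{Quant}
\big|\langle gv,v\rangle-\rho_\sigma(g)\|v\|^2\big|\le\eta\|v\|^2+C_0\|(\K-\sigma)v\|^2
\end{equation}
whenever $\|(H-E)v\|\le(R+\|V\|_\infty)\|v\|$ for some $E\ge E_0$.

Let $0\le f\le1$ be continuous, equal to one at $\sigma$, and supported within $\delta$ of $\sigma$. Put $v_n:=f(\K)u_n$. We apply Lemma \ref{LemLoc} with $\mathsf P=H_V$, and call the pieces $v_{n,E}$. Since
\[
\|e^{isH_V}G[g]e^{-isH_V}-G[g]\|\le|s|\,\|g\|_\infty\|\chi'\|_{L^1},
\]
the localization error is $O(1/R)$. The pieces with $E\le E_0$ contribute $o(1)$, because $v_n\rightharpoonup0$. For $E\ge E_0$ we apply (\ref{Quant}) to $e^{-itH_V}v_{n,E}$. By (\ref{IMS}), the compactness of $[\K,e^{-itH_V}]$ and dominated convergence,
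\[
\limsup_n\iint\chi(t)\|(\K-\sigma)e^{-itH_V}v_{n,E}\|^2dE\,dt\le\limsup_n\|(\K-\sigma)v_n\|^2=O(\delta^2).
\]
Using (\ref{PiA}), we conclude that
\[
\Big|\int gf^2d\Pi-\rho_\sigma(g)\int f^2dm\Big|=O(R^{-1}+\eta+C_0\delta^2).
\]
Let first $\delta\to0$, then $\eta\to0$ and $R\to\infty$.

(ii) Put $v_n:=f(\K)u_n$, and apply Lemma \ref{LemLoc} with $\mathsf P=P$ and $G=G[\A]$. Its hypothesis holds by Lemma \ref{LemComm}. Fix $R$. The piece $v_{n,\alpha}$ lies in $\mathcal H(\alpha,R)$, and it vanishes unless $\alpha$ is within $R$ of the cone of slopes $\Sigma$. Bounded sets of $\alpha$ contribute $o(1)$ as $n\to\infty$. By Lemma \ref{LemRes}, as $|\alpha|\to\infty$,
\[
(c-o(1))\|v_{n,\alpha}\|^2\le\langle G[\A]v_{n,\alpha},v_{n,\alpha}\rangle\le\big(C\max_\Sigma\rho_\sigma(g_\sigma)+o(1)\big)\|v_{n,\alpha}\|^2,
\]
uniformly in $n$. Integrate in $\alpha$, let $n\to\infty$, and use (\ref{PiA}). Since $c$ and $C$ do not depend on $R$, we may then let $R\to\infty$.
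\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLim}]
The singular values give the first three terms. Let $N\subset\Ob$ be a compact Lebesgue-null set, and take continuous functions $g$ decreasing to $\mathbf 1_N$. By Dini's theorem, $\rho_\sigma(g)\to0$ uniformly on compact intervals of regular values. The upper bound in Theorem \ref{ThmComplete}(ii) shows that the regular part of $\Pi$ gives no mass to $N$. So its $z$-marginal has a density $\varrho$.

Now let $\sigma\in\operatorname{supp}m$ be regular, and let $g\ge0$ be continuous and not identically zero on $\Omega_\sigma$. Then $\rho_{\sigma'}(g)>0$ for $\sigma'$ near $\sigma$. The lower bound in Theorem \ref{ThmComplete}(ii) gives $\int g\varrho\,dz>0$.
\end{proof}

\section{Observability and examples}

The following consequence of Theorem \ref{ThmComplete} serves for both parts of Theorem \ref{ThmObs}.

\begin{proposition}\label{PropCrit}
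Let $\A$ be a non-negative observable with $\rho_\sigma(g_\sigma)>0$ for all $\sigma\in[-1,B^2]$. If $u_n\rightharpoonup0$ and $\langle G[\A]u_n,u_n\rangle\to0$, then $\|u_n\|\to0$.

On the other hand, for each singular $\sigma$ there are unit vectors $u_n\rightharpoonup0$ such that $\langle G[\A]u_n,u_n\rangle\to\rho_\sigma(g_\sigma)$ for every observable $\A$.
\end{proposition}

\begin{proof}
Pass to a subsequence for which $m$ and $\Pi$ exist. The $\sigma$-marginal of $g_\sigma\Pi$ has total mass zero. By Theorem \ref{ThmComplete}, it dominates a positive multiple of $m$ at each singular value and near each regular value. Hence $m=0$, that is, $\|u_n\|\to0$.

By Proposition \ref{PropLattice}, every regular value is an accumulation point of the sequence $(\sigma_j)$, and therefore so is every singular value. Take $u_n=\varphi_{j_n}$ with $j_n\to\infty$ and $\sigma_{j_n}\to\sigma$. Then $m=\delta_\sigma$, and Theorem \ref{ThmComplete}(i) applies.
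\end{proof}

We next express the boundary observation through an observable. Put $\Lambda:=(H_V+\|V\|_\infty)^{1/2}$. The norm $\|\Lambda u\|$ is equivalent to that of $H_0^1(\Omega)$, and (\ref{Schrod}) conserves it. The operator $\Lambda-H^{1/2}$ is bounded, by the operator monotonicity of the square root.

\begin{proposition}\label{PropBd}
The map $u_0\mapsto\partial_nu$ is bounded from $H_0^1(\Omega)$ to $L^2((-T,T)\times\partial\Omega)$ for every $T$. For each smooth $b\ge0$ there is a non-negative observable $\A$ such that, whenever $u_n\rightharpoonup0$ in $H_0^1(\Omega)$,
\begin{equation}\label{BdInt}
\int\chi(t)\int_{\partial\Omega}b\,|\partial_ne^{-itH_V}u_n|^2dl\,dt=2\langle G[\A]\Lambda u_n,\Lambda u_n\rangle+o(1).
\end{equation}
Its symbol has the following properties.
\begin{enumerate}
\item[(a)] For $\sigma=-1$ and $\sigma=0$, the number $\rho_\sigma(g_\sigma)$ is the sum of the values of $b$ at the two ends of the corresponding axis, divided by the length of that axis.
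\item[(b)] If $b$ is positive at an end of the minor axis, then $\rho_\sigma(g_\sigma)>0$ for every $\sigma\in(-1,0)\cup(0,B^2]$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a solution with $u_0\in D(H)$ we have
\[
2\re\langle Hu,\mathsf Xu\rangle=\partial_t\re\langle iu,\mathsf Xu\rangle-2\re\langle Vu,\mathsf Xu\rangle .
\]
So (\ref{Rellich}) gives
\begin{equation}\label{RellichT}
\int\chi\int_{\partial\Omega}X\cdot n\,|\partial_nu|^2dl\,dt=2\int\chi\int_\Omega\mathsf D\nabla u\cdot\nabla\overline u\,dz\,dt+O(\|u_0\|\,\|\nabla u_0\|).
\end{equation}
The choice $X=z$ proves the first assertion. By density, (\ref{RellichT}) then holds for all $u_0\in H_0^1(\Omega)$.

Let $\psi_0(r)$ be smooth, equal to one near $r_0$ and to zero for $r\le r_0/2$. Put
\[
\Phi:=(r-r_0)\,\psi_0(r)\,\frac{b(\theta)}{(B^2+\sin^2\theta)^{1/2}},\qquad
X=X^1\partial_r+X^2\partial_\theta:=(\partial_r\Phi)\,\partial_r-(\partial_\theta\Phi)\,\partial_\theta .
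\]
On $\partial\Omega$ we have $X\cdot n=q^{1/2}X^1=b$ and $X^2=0$. In the orthonormal frame associated with $(r,\theta)$,
\[
\mathsf D_{11}=\partial_rX^1+\frac{X(q)}{2q},\qquad\mathsf D_{22}=\partial_\theta X^2+\frac{X(q)}{2q},\qquad\mathsf D_{12}=\tfrac12(\partial_\theta X^1+\partial_rX^2)=0 .
\]
The matrix $\kappa$ is diagonal in the same frame, and its eigenvalues are distinct on the support of $X$. Hence $\mathsf D=g^0\,\mathrm{Id}+g^1\kappa$, with $g^0$ and $g^1$ smooth on $\Ob$. Let $\A$ be the corresponding observable. Its symbol satisfies
\begin{equation}\label{Symb}
q\,g_\sigma=q_1\mathsf D_{11}+q_2\mathsf D_{22}=q_1\partial_rX^1+\tfrac12q_1'X^1+q_2\partial_\theta X^2+\tfrac12q_2'X^2 .
\end{equation}

Integrate by parts, and use $K=\K H$ and the boundedness of $[H^{1/2},g^0]$ and $[H^{1/2},g^1]$. This gives, for $u\in D(H)$ and by density for $u\in H_0^1(\Omega)$,
\[
\int_\Omega\mathsf D\nabla u\cdot\nabla\overline u\,dz=\langle\A H^{1/2}u,H^{1/2}u\rangle+O(\|u\|\,\|\nabla u\|).
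\]
Together with (\ref{RellichT}) and $\|u_n\|\to0$, this proves (\ref{BdInt}). Together with (\ref{Rellich}), it shows that every quasimode satisfies
\[
2\langle\A v_n,v_n\rangle=E_n^{-1}\int_{\partial\Omega}b\,|\partial_nv_n|^2dl+o(1).
\]
So $\A$ is non-negative.

For (a), consider the part of the axis that meets the support of $X$. There $q_2=q_2'=0$, $q_1=q$ and $dl=q^{1/2}dr$. By (\ref{Symb}), $g_\sigma\,dl=\partial_r(q^{1/2}X^1)\,dr$, and integration gives the claim.

For (b), let first $\sigma$ be regular. On $\Omega_\sigma$, formula (\ref{Symb}) shows that $g_\sigma\,d\rho_\sigma$ is a positive multiple of
\[
\big(q_2^{-1/2}\partial_r(q_1^{1/2}X^1)+q_1^{-1/2}\partial_\theta(q_2^{1/2}X^2)\big)\,dr\,d\theta .
\]
The integral of this expression is
\[
(B^2-\sigma)^{1/2}\int_{\{q_2>0\}}X^1(r_0,\theta)\,q_2^{-1/2}d\theta .
\]
It is positive, since $\{q_2>0\}$ contains $\theta=\pm\pi/2$. For $\sigma=B^2$, we have $g_\sigma=\frac12q_1'(r_0)\,q^{-3/2}b$ on $\partial\Omega$, and $q_1'(r_0)>0$.
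\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmObs}]
\emph{Necessity.} Choose $\chi$ positive on $[0,T]$. If $a$ vanishes on one of the three curves, the second part of Proposition \ref{PropCrit} contradicts (\ref{ObsInt}).

Suppose that $b$ vanishes at both ends of an axis. Let $(u_n)$ be the sequence that Proposition \ref{PropCrit} attaches to this axis, and take the initial data $\Lambda^{-1}u_n$. There are smooth majorants of $b$ that are arbitrarily small at the two ends. By (\ref{BdInt}) and Proposition \ref{PropBd}(a), the right side of (\ref{ObsBd}) tends to zero. The left side does not.\smallskip

\emph{Sufficiency.} In case (i), take $\A=a$ and work in $L^2(\Omega)$. The closure of $\Omega_\sigma$ contains $\partial\Omega$ if $\sigma>0$, and it contains the minor axis if $\sigma<0$. So $\rho_\sigma(a)>0$ for every $\sigma$. In case (ii), replace $b$ by a smooth non-negative minorant satisfying the same condition. Take the observable of Proposition \ref{PropBd}, and work in $H_0^1(\Omega)$ with the norm $\|\Lambda\cdot\|$.

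In both cases, Proposition \ref{PropCrit} gives the following, since $\chi$ may have arbitrarily small support. A weakly null sequence of data whose observation on some open interval tends to zero converges strongly to zero. In particular, the space $N_I$ of data with zero observation on an open interval $I$ has finite dimension. By Lemma \ref{LemBLR}, it is spanned by eigenfunctions of $H_V$. Such an eigenfunction vanishes on an open subset of $\Omega$, or has zero Cauchy data on an arc of $\partial\Omega$. Unique continuation for $-\Delta+V$ with bounded $V$ gives $N_I=\{0\}$.

If the observability inequality failed, there would be normalized data whose observation on $(0,T)$ tends to zero. All their weak limits would lie in $N_{(0,T)}=\{0\}$. The data would then converge strongly to zero, a contradiction.
\end{proof}

As an example, let $a$ be positive only on small neighbourhoods of the vertices $(\sqrt{1+B^2},0)$ and $(0,B)$. Consider the inscribed rectangle whose corners are the points where the normal makes an angle $\pi/4$ with the axes. It is a billiard trajectory, and it misses both neighbourhoods. So geometric control fails, whereas (\ref{ObsInt}) holds for every $T>0$.

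Applied to stationary solutions, Theorem \ref{ThmObs} gives $\int a|\varphi|^2dz\ge c\|\varphi\|^2$ for all eigenfunctions $\varphi$ of $H_V$, whenever $a$ satisfies the condition in (i). No separability of $V$ is required. By Theorem \ref{ThmLim}, the limits of the densities $|\varphi|^2$ are absolutely continuous off the three curves. In particular they give no mass to any other periodic billiard trajectory.

\section{Appendix: Schr\"odinger equations on the circle}

We first record the uniqueness argument of Bardos, Lebeau and Rauch \cite{BLR}. Consider a unitary group $e^{-it\mathcal L}$ and an observation of its trajectories that commutes with time translations. For a bounded open interval $I$, let $N_I$ be the space of data whose observation vanishes on $I$.

\begin{lemma}\label{LemBLR}
If every $N_I$ has finite dimension, then every $N_I$ is spanned by eigenvectors of $\mathcal L$.
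\end{lemma}

\begin{proof}
The space $N_I$ is the decreasing intersection of the $N_{I'}$ with $I'\Subset I$. So $N_I=N_{I'}$ for some such $I'$. For small $|s|$ we get $e^{-is\mathcal L}N_I\subset N_{I'}=N_I$. Thus $N_I$ is a finite-dimensional invariant subspace of the group.
\end{proof}

The next result is a variant of the one-dimensional estimates in \cite{BZ,BBZ}. We prove it because we need uniformity in all the parameters. The circle $\T$ carries its normalized measure.

\begin{proposition}\label{PropCircle}
Let $\mathcal L=\mu D^2+\tau D+W$ on $L^2(\T)$, where $\mu$, $\tau$ and $W$ are real, $|\mu|\ge\mu_0>0$ and $\|W\|_\infty\le M$. Let $0\le g\in L^\infty(\T)$, and let $I$ be an interval of length $T$. Then, for all $v\in L^2(\T)$,
\[
\int_I\int_\T g\,|e^{-it\mathcal L}v|^2dx\,dt\le C(\mu_0,M,T)\,\|g\|_{L^1}\|v\|^2 .
\]
If moreover $g\le M$ and $\int g\ge\delta>0$, then the left side is at least $c\|v\|^2$, where $c=c(\mu_0,M,\delta,T)>0$.
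\end{proposition}

\begin{proof}
By time reversal we may assume $\mu>0$. Rescaling time by $\mu/\mu_0$ replaces $\mu$ by $\mu_0$ and does not increase $\|W\|_\infty$. The rescaled interval contains at least $\mu/(2\mu_0)$ disjoint intervals of length $T$, and it is covered by at most $2\mu/\mu_0$ of them. By conservation of the norm, it suffices to treat $\mu=\mu_0$ and $I=(0,T)$. After multiplication by characters in $x$ and $t$, we may assume
\[
\mathcal L=\mathcal L_0+W,\qquad\mathcal L_0=\mu_0(D-\beta)^2,\qquad0\le\beta\le1 .
\]
The eigenvalues $\mu_0(\ell-\beta)^2$ of $\mathcal L_0$ form two sequences, $\ell\ge1$ and $\ell\le0$. In each sequence, consecutive square roots differ by $\mu_0^{1/2}$.\smallskip

\emph{Upper bound.} For $W=0$ and fixed $x$, the solution is a sum of two exponential series in $t$, each with gaps at least $\mu_0$. The direct half of Ingham's inequality gives $\int_I|e^{-it\mathcal L_0}v(x)|^2dt\le C\|v\|^2$, uniformly in $x$. Integrate against $g$. The general case follows from Duhamel's formula and Minkowski's inequality.\smallskip

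\emph{Lower bound at high energy.} If $v$ has at most two Fourier modes, then
\[
|v(x)|^2\ge\|v\|^2\big(1-|\cos(\ell x+x_0)|\big)
\]
for some integer $\ell\ne0$ and some $x_0$. The last factor is smaller than $\eta$ only on a set of measure $O(\eta^{1/2})$. Hence $\langle gv,v\rangle\ge c_1\|v\|^2$, with $c_1=c_1(M,\delta)>0$.

Now let $v$ have $\mathcal L$-spectrum in $[E-R,E+R]$. Then $\|(\mathcal L_0-E)v\|\le(R+M)\|v\|$. For large $E$, all but at most two eigenvalues of $\mathcal L_0$ are at distance at least $c'E^{1/2}$ from $E$. So $\langle gv,v\rangle\ge\frac12c_1\|v\|^2$ when $E$ is large in terms of $R$, $\mu_0$, $M$ and $\delta$.

Take $\chi\in C_c^\infty(I)$ non-negative with integral one, and put $G:=\int\chi(t)e^{it\mathcal L}ge^{-it\mathcal L}dt$. We have
\begin{equation}\label{LipG}
\|e^{is\mathcal L}Ge^{-is\mathcal L}-G\|\le M\|\chi'\|_{L^1}|s| .
\end{equation}
Lemma \ref{LemLoc}, with a large fixed $R$, gives a threshold $E_1\ge M$, uniform in $\beta$, $W$ and $g$, such that
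\begin{equation}\label{High}
\langle Gv,v\rangle\ge\tfrac14c_1\|v\|^2\qquad\text{if $v$ has $\mathcal L$-spectrum in }[E_1,\infty).
\end{equation}
This argument works for every interval, so all the spaces $N_I$ have finite dimension. An eigenfunction in $N_I$ vanishes on a set of positive measure. It then vanishes together with its derivative at some point, and so it is zero. By Lemma \ref{LemBLR}, $N_I=\{0\}$.\smallskip

\emph{Uniformity.} Suppose that the lower bound fails. Then there are $\beta_n$, $W_n$, $g_n$ and unit vectors $v_n$ whose observations on $I$ tend to zero. Since $0\le G_n\le M$, we have $G_nv_n\to0$.

Let $\psi_1\in C_c^\infty(-2,2)$ equal one on $[-1,1]$. By (\ref{LipG}) and Fourier inversion, $\|[G_n,\psi_1(\mathcal L_n/E)]\|\le C/E$. So (\ref{High}) gives
\[
\limsup_n\|(1-\psi_1(\mathcal L_n/E))v_n\|\le C/E,\qquad E\ge E_1 .
\]
For fixed $E$, the functions $e^{-it\mathcal L_n}\psi_1(\mathcal L_n/E)v_n$ are bounded in $H^1(\T)$, and they are equi-Lipschitz in $t$ with values in $L^2(\T)$. Hence a subsequence of $e^{-it\mathcal L_n}v_n$ converges in $C(\overline I;L^2(\T))$.

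We may also assume that $\beta_n$ converges and that $W_n$ and $g_n$ converge weakly-$*$. Their limits satisfy the hypotheses of the proposition. The limit function solves the limit equation, has norm one, and has zero observation on $I$. This contradicts $N_I=\{0\}$.
\end{proof}

\end{document}
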